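# Mean curvature flows with bounded mean curvature and prescribed singular times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer two questions about closed embedded mean curvature flows in smooth Riemannian manifolds, using metrics on $\mathbb R^{n+1}$ arbitrarily close to the Euclidean one. For every $n\ge3$, a sphere can become singular while its mean curvature stays bounded, and its singular times can form any compact set. For every $n\ge 2$, a mean-convex flow can have uncountably many singular times.

## 1. Introduction

Consider mean curvature flow starting from a smooth closed embedded $n$-dimensional hypersurface.

**The extension problem** asks whether the mean curvature $H$ must blow up at the first singular time [Man, Open Problem 2.4.10]. Huisken [Hu] showed that $|A|$ blows up, and Cooper [Co] that $|H||A|$ does. In Euclidean space the answer is yes for Type I singularities (Le–Šešum [LeS]) and for $n=2$ (Li–Wang [LW]).

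Stolarski [St] showed that some of Velázquez's solutions [Ve] have bounded $H$; see [Liu] for compact examples and [SS] for higher codimension. These hypersurface examples are modelled on stable minimal cones and need $n\ge7$. For $3\le n\le6$, blow-up of $H$ in $\mathbb R^{n+1}$ is conjectured ([Ha, Conjecture 1.1]; see also [LiS]). Han [Ha] proved that either $H$ or the Morse index blows up.

**The finiteness problem** asks whether there are only finitely many singular times. Colding and Minicozzi [CM, Conjecture 1.6] conjecture that a closed flow in $\mathbb R^{n+1}$ with only cylindrical singularities has a singular set with finitely many components. For surfaces this would give finitely many singular times.

For mean-convex surfaces, White's theorem [Wh] bounds the Hausdorff dimension of the singular times by $1/2$. Finiteness is known for rotated graphs [AAG], for generic surfaces and generic mean-convex hypersurfaces [DHS], and under additional hypotheses on the singular set [Ze]. Chen [Ch] produces any finite number of successive degenerate neckpinches. Miura [Mi] obtains infinitely many singular times, but from a non-smooth initial surface. Tsiamis [Ts] prescribes the singular set of a noncompact flow at a single time, after a small change of the ambient metric.

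We show that both problems have negative answers for smooth ambient metrics. Fix any $k\in\mathbb N$ and $\tau>0$. Call a time-independent $C^\infty$ metric $g$ on $\mathbb R^{n+1}$ *almost Euclidean* if it equals the Euclidean metric $g_0$ outside a compact set and $\|g-g_0\|_{C^k}<\tau$.

**Theorem 1.** *Let $n\ge3$ and let $K\subset(0,1)$ be any nonempty compact set. There are an almost Euclidean metric $g$ and an integral Brakke flow $(M_t)_{0\le t\le1}$ in $(\mathbb R^{n+1},g)$ with the following properties.*

1. *For $t\notin K$, $M_t$ is a smooth embedded sphere.*
2. *For $t\in K$, $M_t$ has exactly one singular point, with tangent cone $\{(x,y)\in\mathbb R^2\times\mathbb R^{n-1}:(n-2)|x|^2=|y|^2\}$. Away from these points the flow is a smooth mean curvature flow.*
3. *$|H|<\tau$ at all regular points, while $\sup_{M_t}|A|\to\infty$ as $t\uparrow\min K$.*

Thus $H$ need not blow up in any of the dimensions $3\le n\le 6$. Taking $K$ of positive measure also shows that a flow from a smooth closed hypersurface need not be smooth at almost every time.

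**Theorem 2.** *Let $n\ge2$, and let $K\subset\mathbb R$ be a compact set of upper Minkowski dimension zero with at least two points. There are an almost Euclidean metric and a smooth, strictly mean-convex, embedded $S^1\times S^{n-1}$ whose level set flow has set of singular times exactly $a+\delta K$, for some $a,\delta>0$. All singularities are modelled on $\mathbb R\times S^{n-1}$, and the spacetime singular set is totally disconnected.*

For the Cantor set $K=\{\sum_j a_j2^{-j^2}:a_j\in\{0,1\}\}$ and $n=2$, we get a mean-convex torus with uncountably many singular times and singular components.

To my knowledge, neither a bounded-$H$ singularity with $3\le n\le 6$ nor infinitely many singular times was known for a smooth closed embedded initial hypersurface in any ambient manifold. The two conjectures for the exactly Euclidean metric are not decided here. The theorems show that no proof of them can be stable under smooth perturbation of the metric.

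**Method.** The key idea comes from Tsiamis [Ts], who follows Simon [Si]. One desingularizes a model at a scale that is exponentially small near a prescribed closed set. The resulting error vanishes to infinite order on that set, and the arrival time equation lets one absorb it into the metric.

We place the closed set in time. For Theorem 1 this creates a new difficulty: the flow is not mean-convex, so it has no arrival time, and the metric may not depend on $t$. We therefore make the cone translate. The arrival time is then two-valued (§4), and we find one metric that corrects both branches (§5). We also replace the exact solutions of [Ts] by solutions to infinite order, and its transport equation by an explicit formula.

## 2. Two tools

All objects are families depending on a small parameter $\delta>0$. **Constants and radii never depend on $\delta$.** We write $a\asymp b$ if $a=\theta b$ with $\theta$ between two positive constants. Fix an even cutoff $\zeta\in C_c^\infty((-1,1);[0,1])$ with $\zeta=1$ on $[-\frac12,\frac12]$.

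Let $d$ be a bounded positive weight on an open set. A smooth function is

- *tempered* if each of its derivatives, including the zeroth, is $O(d^{-N})$ for some $N$;
- *negligible* if each of its derivatives is $O(\delta^{1/5}d^{N})$ for every $N$.

A tempered function times a negligible one is negligible. We often use the following elementary fact: a smooth function on an open set, all of whose derivatives tend to $0$ at the boundary, extends smoothly by zero.

### 2.1. Solving to infinite order

Let $\epsilon(s)\ge0$ be a smooth function of one variable with
$$\epsilon\le C\delta,\qquad |\epsilon^{(l)}|\le C_{l,\eta}\,\epsilon^{1-\eta}\quad(l\ge1,\ 0<\eta<1).\tag{2.1}$$
For $Y$ in a Euclidean space put $\rho=(|Y|^2+\epsilon(s)^2)^{1/2}$ and $D=D_Y$. Let $S^\beta$ be the Fréchet space of smooth $F(Y)$ with $|D^jF|\le C_j(1+|Y|)^{\beta-j}$.

Let $\mathcal A^\beta_\kappa$ consist of the smooth functions $f(Y,s)$, defined on $\{\epsilon>0,\ \rho<\rho_f\}$ for some $\rho_f\in(0,1]$, such that
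$$|D^j\partial_s^lf|\le C_{j,l,\eta}\,\epsilon^{\kappa-\eta}\rho^{\beta-j}\qquad\text{for all }j,l\ge0,\ \eta>0 .$$
We allow $\rho_f$ to shrink, and abbreviate $\mathcal A^\beta=\mathcal A^\beta_{1/4}$. The following rules come from (2.1), the chain rule and $\epsilon\le\rho$.

- Both indices add under products. The operator $D$ lowers $\beta$ by one, and $\partial_s$ preserves each class.
- $\mathcal A^\beta_\kappa\subset\mathcal A^{\beta+\kappa-\kappa'}_{\kappa'}$ for $\kappa'\le\kappa$.
- $\epsilon^a\in\mathcal A^0_a$ and $\rho^a\in\mathcal A_0^a$. If $F\in S^\beta$, then $\epsilon^\beta F(Y/\epsilon)\in\mathcal A^\beta_0$.
- If a tuple in $\mathcal A^0_0$ takes values in a compact subset of the domain of a smooth function, the composition lies in $\mathcal A_0^0$.

Elements of $\mathcal A^\beta$ extend smoothly by zero across $\{\epsilon=0,\ Y\neq0\}$ and are tempered for the weight $\rho$.

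Let $L$ be a second-order linear operator in $Y$ whose coefficients of order $j$ lie in $S^{j-2}$. Define $L_\epsilon$ by $L_\epsilon[F(\cdot/\epsilon)]=\epsilon^{-2}(LF)(\cdot/\epsilon)$.

**Lemma 3.** *Suppose $L$ has a continuous linear right inverse $G_\beta:S^{\beta-2}\to S^\beta$ for a dense set of $\beta>\beta_0$. Let $\mathcal N$ be a nonlinear differential operator such that*
$$\mathcal N(0)\in\mathcal A^{\beta_0-7/4},\qquad \mathcal N(w+w')-\mathcal N(w)-L_\epsilon w'\in\mathcal A^{\beta-7/4}\tag{2.2}$$
*whenever $w\in\mathcal A^{\beta_0}$, $w'\in\mathcal A^\beta$ and $\beta\ge\beta_0$. Then there is $w\in\mathcal A^{\beta_0}$ such that $\mathcal N(w)$, extended by zero, is negligible for the weight $\rho$ on some set $\{0<\rho<\rho_0\}$. The same holds with all functions radial in $Y$.*

*Proof.* Let $f\in\mathcal A^{\beta-2}$, where $G_\beta$ exists. Multiply $f$ by $\zeta(\rho/\rho_f)$ and set $\hat f(Y,s)=\epsilon^{2-\beta}f(\epsilon Y,s)$. Every $S^{\beta-2}$-seminorm of $\partial_s^l\hat f$ is $O(\epsilon^{1/4-\eta})$, and $G_\beta$ commutes with $\partial_s$. Hence $w'=\epsilon^\beta(G_\beta\hat f)(Y/\epsilon,s)$ lies in $\mathcal A^\beta$ and solves $L_\epsilon w'=f$ for small $\rho$.

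Choose $\beta_{j+1}\in[\beta_j+\frac18,\beta_j+\frac14]$ in the dense set. Put $W_0=0$, and suppose $\mathcal N(W_j)\in\mathcal A^{\beta_j-7/4}\subset\mathcal A^{\beta_{j+1}-2}$. Solve $L_\epsilon w_{j+1}=-\mathcal N(W_j)$ with $w_{j+1}\in\mathcal A^{\beta_{j+1}}$. By (2.2), $W_{j+1}=W_j+w_{j+1}$ satisfies the next hypothesis.

We now take a Borel sum. The cutoffs $\zeta(\rho/r)$ are bounded in $\mathcal A_0^0$ uniformly in $r$. So each $\mathcal A^{\beta_{j-1}}$-seminorm of $\zeta(\rho/r)w_j$ tends to $0$ with $r$. Choose $r_j\downarrow0$ so that those with at most $j$ derivatives and $\eta=1/j$ are at most $2^{-j}$.

Then $w=\sum_j\zeta(\rho/r_j)w_j$ satisfies $w-W_j\in\mathcal A^{\beta_j}$ for all $j\geq 0$. By (2.2), $\mathcal N(w)\in\mathcal A^{\beta_j-2}$ for all $j$. The estimate for $j=0$ covers the region where $\rho$ is bounded below, so all these estimates hold on one set $\{\rho<\rho_0\}$. Finally, $\epsilon^{1/5}\le C\delta^{1/5}$. ∎

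### 2.2. Changing the metric

Where $dT\ne0$, the level sets $\{T=t\}$ move by mean curvature in a metric $g$ exactly when
$$\mathcal R_g(T):=\operatorname{div}_g\frac{\nabla^g T}{|dT|_g}+\frac1{|dT|_g}=0 .$$

**Lemma 4.** *Let $p\in\{1,2\}$ and $n\geq 2$. Let $T_1,\dots,T_p$ have independent differentials on a flat $(n+1)$-manifold with metric $g_0$. Put $v_i=|\nabla T_i|^{-1}$, $\nu_i=v_i\nabla T_i$ and $\mathcal F=\bigcap_i\ker dT_i$. Given sections $Z_i$ of $\mathcal F$ and a function $\mu>-1$, let $\lambda=\sqrt{1+\mu}$, and define a bundle map $\Theta$ and a metric $g$ by*
$$\Theta\nu_i=\lambda^{-1}(\nu_i+Z_i),\qquad \Theta|_{\mathcal F}=\lambda^{\frac{p-1}{n+1-p}}\,\mathrm{id},\qquad g(\Theta\,\cdot,\Theta\,\cdot)=g_0 .$$
*Then, for each $i$,*
$$\lambda\,\mathcal R_g(T_i)=\mathcal R_{g_0}(T_i)+\operatorname{div}Z_i+\mu v_i,\qquad |dT_i|_g^{-1}=\lambda v_i.\tag{2.3}$$

*Proof.* We have $\det\Theta=\lambda^{-1}$, so $\mathrm{vol}_g=\lambda\,\mathrm{vol}_{g_0}$. Also $dT_i\circ\Theta=\lambda^{-1}dT_i$. Hence $|dT_i|_g=(\lambda v_i)^{-1}$, and the $g$-unit normal is $\Theta\nu_i$. Its $g$-divergence is $\lambda^{-1}\operatorname{div}(\nu_i+Z_i)$. ∎

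## 3. A translating cone, smoothed at scale $\epsilon(t)$

In §§3–5, $n\ge3$, $\mathbb R^{n+1}=\mathbb R^2_x\times\mathbb R^{n-1}_y$ and $\alpha=(n-2)^{-1/2}$. The *graph* of $u(y,t)$ is $\{|x|=u(y,t)\}$. Put $W=\sqrt{1+|Du|^2}$ and
$$\mathcal H(u)=\Delta u-\frac{D^2u(Du,Du)}{W^2}-\frac1u,\qquad \mathcal E(u)=\mathcal H(u)-u_t .$$
The outward components of the velocity and of the mean curvature vector are $u_t/W$ and $\mathcal H(u)/W$. So Euclidean mean curvature flow is the equation $\mathcal E(u)=0$.

On each component $(a,b)$ of $\mathbb R\setminus\delta K$ put
$$\epsilon(t)=\delta e^{-\Lambda(t)},\qquad \Lambda=\frac1{t-a}+\frac1{b-t},$$
with $1/\infty=0$. Put $\epsilon=0$ on $\delta K$. Since $|\epsilon^{(l)}|\le C_l(1+\Lambda)^{2l}\epsilon$, this function is smooth and satisfies (2.1).

The following minimal hypersurface is classical; see [Al] for $n=3$.

**Lemma 5.** *There is a smooth radial solution $U(r)$, $r=|Y|$, of $\mathcal H(U)=0$ on $\mathbb R^{n-1}$ with $U\asymp1+r$ and $U'/r\asymp(1+r)^{-1}$. For $r\ge1$ and all $j\geq 0$, $|\partial_r^j(U-\alpha r)|\le C_jr^{-j}$. The function $U-rU'$ is not $O(r^{1-n})$.*

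*Proof.* Take the regular local solution of
$$\frac{U''}{1+U'^2}+\frac{n-2}rU'=\frac1U,\qquad U(0)=1,\quad U'(0)=0.$$
Then $U''(0)>0$, and $U''>0$ at any later zero of $U'$. So $U'>0$ for $r>0$.

Let $z=U/r$ and $p=U'$, and let a dot denote $r\,d/dr$. Then
$$\dot z=p-z,\qquad \dot p=(1+p^2)\big(z^{-1}-(n-2)p\big).$$
The function $\int_\alpha^p\frac{\sigma-\alpha}{1+\sigma^2}d\sigma+\frac z\alpha-\log z$ has compact sublevel sets in $\{z>0\}$. Its derivative along orbits is
$$-(n-2)(p-\alpha)^2-\frac{(z-\alpha)^2}{\alpha z}.$$
So the solution is global and $(z,p)\to(\alpha,\alpha)$.

The linearization at this point has characteristic polynomial $X^2+nX+2(n-1)$, whose roots have real parts in $(-n,-1)$. Hence $(z-\alpha,p-\alpha)$ is $O(r^{-1})$ together with all its dot derivatives. As the orbit is nonconstant, it is not $O(r^{-n})$. Since $U-rU'=-r\dot z$ and $p=z+\dot z$, the last claim follows. ∎

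Let $L$ be the linearization of $\mathcal H$ at $U$:
$$Lw=\frac{w_{rr}}{1+U'^2}+\Big(\frac{n-2}r-\frac{2U'U''}{(1+U'^2)^2}\Big)w_r+\frac{\Delta_{S^{n-2}}w}{r^2}+\frac w{U^2}.$$
We have $Lw=WJ(w/W)$, where $J$ is the Jacobi operator of the graph of $U$.

We use two standard facts about the weighted Hölder spaces $C^{j,1/2}_\beta$ of functions of size $r^\beta$. Both hold for all $\beta>1$ outside a discrete set. By averaging, both also hold within the class of $O(2)$-invariant functions.

- **(F1)** On a smooth asymptotically conical minimal hypersurface of dimension $n$, the map $J:C^{2,1/2}_\beta\to C^{0,1/2}_{\beta-2}$ is Fredholm. Its range is the annihilator of the Jacobi fields of size $O(r^{2-n-\beta})$ ([LM]; see [Mar] for Hölder spaces).
- **(F2)** On the punctured unit ball of a minimal cone with smooth link, $J:C^{2,1/2}_\beta\to C^{0,1/2}_{\beta-2}$ has a bounded right inverse [CHS].

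**Lemma 6.** *For $\beta>1$ outside a discrete set, $L$ has a continuous right inverse $S^{\beta-2}\to S^\beta$.*

*Proof.* By (F1) and Schauder estimates, it suffices to show that $Lw=0$ and $w=O(r^{1-n})$ imply $w=0$. Let $f(r)$ be the coefficient in $w$ of a spherical harmonic of degree $\ell$.

For $\ell=0$ and $\ell=1$, the solutions regular at $0$ are the multiples of $U-rU'$ and of $U'$ respectively; they come from dilations and translations. Neither is $O(r^{1-n})$, so $f=0$.

For $\ell\ge2$, the quotient $f/U'$ tends to $0$ at both $0$ and $\infty$. It solves a second-order equation with positive leading coefficient and zeroth-order coefficient $[(n-2)-\ell(\ell+n-3)]r^{-2}<0$. So $f=0$ by the maximum principle. ∎

**Lemma 7.** *On a punctured ball about $0$ there is a solution $\phi=\alpha|Y|+h$ of $\mathcal H(\phi)+\partial_1\phi=0$ with $|D^jh|\le C_j|Y|^{7/4-j}$ for all $j$.*

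*Proof.* Choose $\beta\in(\frac74,2)$ as in (F2). The map
$$(h,\sigma)\mapsto\mathcal H(\alpha r+h)+\sigma\partial_1(\alpha r+h)$$
is smooth from a neighbourhood of $0$ in $C^{2,1/2}_\beta\times\mathbb R$ to $C^{0,1/2}_{\beta-2}$. By (F2) and the implicit function theorem, it has a zero $h_\sigma$ for some small $\sigma>0$. Take $h(Y)=\sigma h_\sigma(Y/\sigma)$. Schauder estimates on dyadic annuli bound the higher derivatives. ∎

Thus $\phi(y-te_1)$ is an exact flow with a moving conical point. Put $U_\epsilon(Y)=\epsilon U(|Y|/\epsilon)$ and $U_0=\alpha|Y|$. From now on $Y=y-te_1$ and $s=t$, so
$$\rho=(|y-te_1|^2+\epsilon(t)^2)^{1/2}.$$
The derivative $\partial_s$ is taken at fixed $Y$, and $\partial_t=\partial_s-\partial_1$ at fixed $y$.

**Proposition 8.** *On some set $\{\rho<\rho_0\}$ there is a continuous function $u^{\rm in}$, smooth and tempered where $\rho>0$, with the following properties.*

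1. *$\mathcal E(u^{\rm in})$ is negligible for the weight $\rho$.*
2. *$|D^j(u^{\rm in}-U_\epsilon)|\le C\rho^{5/4-j}$, and $|D^j\partial_s^lu^{\rm in}|\le C\rho^{3/4-j}$ for $l\ge1$.*
3. *$u^{\rm in}=\phi(Y)$ when $t\in\delta K$. For fixed $r>0$, $u^{\rm in}-\phi(Y)=O(\delta^{1/5})$ in every $C^j$ on $\{|Y|\ge r\}$.*

*Proof.* Where $\epsilon>0$, let
$$h_\epsilon=(1-\zeta(|Y|/\epsilon))h\in\mathcal A_0^{7/4},\qquad u_0=U_\epsilon+h_\epsilon,\qquad \mathcal N(w)=\mathcal E(u_0+w).$$
Here $\mathcal E=\mathcal H+\partial_1-\partial_s$. We check (2.2) with $\beta_0=5/4$.

Write $\mathcal H(u)=\rho^{-1}\mathsf H(\mathbf ju)$, where $\mathbf ju=(u/\rho,Du,\rho D^2u)$ and $\mathsf H$ is smooth when its first argument is positive. The jet $\mathbf jU_\epsilon\in\mathcal A_0^0$ stays in a compact subset of this domain. The jets $\mathbf jh_\epsilon$ and $\mathbf jw$, for $w\in\mathcal A^{5/4}$, lie in $\mathcal A_0^{1/4}$ and tend to $0$ uniformly with $\rho$. Therefore
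$$\rho^{-1}\int_0^1\big[d\mathsf H(\mathbf j(u_0+w+\sigma w'))-d\mathsf H(\mathbf jU_\epsilon)\big]\,\mathbf jw'\,d\sigma\in\mathcal A^{\beta-7/4}.$$
Since also $(\partial_1-\partial_s)w'\in\mathcal A^{\beta-1}$, the second condition in (2.2) holds.

On $\{|Y|<2\epsilon\}$, the identity $\mathcal H(U_\epsilon)=0$ gives $\mathcal N(0)\in\mathcal A_0^{-1/4}$. There $\rho\asymp\epsilon$, so this class equals $\mathcal A^{-1/2}$.

On $\{|Y|>\epsilon\}$ we have $u_0=\phi+b$ with $b=U_\epsilon-U_0\in\mathcal A^0_1$, and
$$\mathcal N(0)=\big[\mathcal H(U_0+b+h)-\mathcal H(U_0+b)-\mathcal H(U_0+h)+\mathcal H(U_0)\big]+(\partial_1-\partial_s)b .$$
The bracket is $\rho^{-1}$ times an average of $d^2\mathsf H(\mathbf jb,\mathbf jh)$, with $\mathbf jb\in\mathcal A_1^{-1}$ and $\mathbf jh\in\mathcal A_0^{3/4}$. So $\mathcal N(0)\in\mathcal A_1^{-5/4}\subset\mathcal A^{-1/2}$. This proves (2.2).

Take $w$ from Lemma 3. Set $u^{\rm in}=u_0+w$ where $\epsilon>0$, and $u^{\rm in}=\phi$ where $\epsilon=0$. On $\{|Y|>\epsilon\}$ we have $u^{\rm in}-\phi=b+w\in\mathcal A^0$. This gives smoothness, and hence (1) and (3).

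The first estimate in (2) holds because $u^{\rm in}-U_\epsilon=h_\epsilon+w$. For the second, $\partial_sU_\epsilon=\epsilon'\cdot(U-rU')(|Y|/\epsilon)\in\mathcal A^0_1$, and $\partial_sh_\epsilon$ is supported where $\rho\asymp\epsilon$. Thus $\partial_su^{\rm in}\in\mathcal A^{3/4}$. ∎

## 4. The two-valued arrival time

Write $y=(y_1,y')$. For small $R>0$ let
$$\mathcal D=\{|y_1|\le R,\ |y'|\le R,\ |t|\le2R\}.$$
For small $\delta$ we have $\rho\le4R\le 1$ and $|\rho_t|\le2$ on $\mathcal D$.

Call $u\in C^0(\mathcal D)$ *$\vartheta$-close* if it is smooth and tempered where $\rho>0$, and
$$\Big|\partial^a u-\partial^a\big[U_e(y-te_1)\big]\big|_{e=\epsilon(t)}\Big|\le\vartheta\rho^{1-|a|}$$
for all derivatives $\partial^a$ in $(y,t)$ of order at most $2$. In this section $u$ is $\vartheta$-close, where $\vartheta=\vartheta(n)$ is a small constant that is fixed from now on. In particular $u\asymp\rho$, and $|u_t|+|Du|\le C$.

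**The fold.** Lemma 5 gives $\partial_1U_\epsilon=Y_1q$ with $q\asymp\rho^{-1}$ and $|Dq|\le C\rho^{-2}$. So for some $c_0(n)\le\frac1{10}$ we have $\partial_1^2U_\epsilon\asymp\rho^{-1}$ in the *wedge* $\{|t-y_1|\le c_0\rho\}$. Let $f$ be either $u_t$ or $-u_{y_1}$. Then $|f-(t-y_1)q|\le\vartheta$, and
$$f_t\asymp-f_{y_1}\asymp\rho^{-1}\ \text{ in the wedge},\qquad f\asymp\operatorname{sgn}(t-y_1)\ \text{ outside it}.\tag{4.1}$$

For fixed $y$, the wedge is a closed interval of times in $(-2R,2R)$, on which $\rho$ varies by at most a factor $2$. Hence $u(y,\cdot)$ strictly decreases until a time $t_*(y)$ and then strictly increases. We call $\{t=t_*(y)\}$ the *fold*, and put $\rho_*=\rho(y,t_*)$.

If $\rho_*>0$, then $u_t(y,t_*)=0$. It follows that $|t_*-y_1|\le C\vartheta\rho_*$ and $|f(y,t_*)|\le2\vartheta$. If $\rho_*=0$, the interval is the single point $t_*=y_1$, and we set $f(y,t_*)=0$. In both cases $\rho\asymp\rho_*+|t-t_*|$. Integrating (4.1) gives
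$$f(y,t)-f(y,t_*)\asymp\frac{t-t_*}{\rho_*+|t-t_*|},\qquad u(y,t)-u(y,t_*)\asymp\frac{(t-t_*)^2}{\rho_*+|t-t_*|}.\tag{4.2}$$

Similarly, for $|t|\le R/2$ the fold is a graph $y_1=\gamma(y',t)$. Put $\rho'=(|y'|^2+\epsilon^2)^{1/2}$. Then $|\gamma-t|\le\rho'/4$, so $\rho\asymp\rho'$ on the fold. By (4.1) and implicit differentiation, $\gamma$ is tempered for the weight $\rho'$.

The last expression in (4.2) grows at least linearly when $|t-t_*|$ is dilated. This has two consequences.

- **(A)** Suppose $u(y,t_1)=u(y,t_2)$ and $d=t_2-t_1>0$. Then $|t_i-t_*|\asymp d$, and therefore
$$\rho(y,t_i)\ge cd,\qquad|u_t(y,t_i)|\ge cd,\qquad u_{y_1}(y,t_1)-u_{y_1}(y,t_2)\ge cd .$$
- **(B)** There is $C_0(n)\geq 1$ with the following property. If $|(y,t)|\le\sigma$, $\sup\epsilon\le\sigma\le R/C_0$ and $t\ne t_*(y)$, then $u(y,t')=u(y,t)$ for some $t'\ne t$ with $|t'|\le C_0\sigma$. Indeed $|t_*|\le2\sigma$, and the intermediate value theorem applies on the other side of $t_*$.

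**The doubly swept region.** Let $\Omega$ be the set of $(x,y)$ with $|y_1|,|y'|<R$ such that
$$|x|=u(y,t_1)=u(y,t_2)\quad\text{for some }-R/2<t_1<t_2<R/2 .$$
By (A), $\Omega$ is open, and the two arrival times $t_1,t_2$ are smooth functions on it, with
$$dt_i=\frac{d|x|-Du(y,t_i)\cdot dy}{u_t(y,t_i)}.\tag{4.3}$$
On $\Omega$ we use the weight $d=t_2-t_1$. Define $\nu_i$ and $v_i$ as in Lemma 4, so that $v_i=(|u_t|/W)(y,t_i)$. Since $u_t<0$ at $t_1$ and $u_t>0$ at $t_2$,
$$\mathcal R_{g_0}(t_i)=(-1)^{i+1}\,(\mathcal E(u)/W)(y,t_i).\tag{4.4}$$

**Lemma 9.** *The map $\Phi=(t_1,t_2,y',x/|x|)$ is a diffeomorphism from $\Omega$ onto*
$$\{-R/2<t_1<t_2<R/2\}\times\{|y'|<R\}\times S^1.$$
*The maps $\Phi^{\pm1}$ and the functions $\nu_i$, $v_i^{\pm1}$, $|\nu_1\wedge\nu_2|^{-1}$ are tempered.*

*Proof.* Fix $t_1,t_2,y'$. By (4.1), the continuous function $y_1\mapsto u(y,t_2)-u(y,t_1)$ is positive at $-R$ and negative at $R$. By (A), it has negative derivative at each zero. So it has exactly one zero, and $\Phi$ is bijective.

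By (A) we have $|x|\ge cd$. Repeated differentiation of (4.3) then shows that $\Phi$, $\nu_i$ and $v_i^{\pm1}$ are tempered. By (4.3) and (A), both $|\nu_1\wedge\nu_2|$ and $|\det\partial(t_1,t_2)/\partial(y_1,|x|)|$ are at least $cd$. The remaining claims follow. ∎

**The ratio of the two speeds.** Work in $\{|y'|\ge R/4\}$, with $d$ small. Put $a=u_{tt}(y,t_*)\geq c$, $b=u_{ttt}(y,t_*)$ and $\tau_i=t_i-t_*$. Taylor expansion of $u(y,t_1)=u(y,t_2)$ gives $\tau_1+\tau_2=-bd^2/(12a)+O(d^3)$. Hence
$$u_t(y,t_1)+u_t(y,t_2)=\tfrac16bd^2+O(d^3),\qquad |u_t(y,t_1)|=\tfrac12ad+O(d^2).$$
Therefore
$$\frac{v_2}{v_1}=1+Q[u](y,t_*)\,d+O(d^2),\qquad Q[u]:=\frac{u_{ttt}}{3u_{tt}}-\partial_t\log W.\tag{4.5}$$
The error depends only on $n$, $R$ and the $C^4$ norm of $u$ on this region. To correct the two branches independently, we will need $Q$ to be nonconstant along the fold.

## 5. Proof of Theorem 1

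We choose $R$, a function $\psi$, radii $r$ and $r_1$, and finally $\delta$, in this order.

By Proposition 8(2), we can fix $R$ so that $u^{\rm in}$ is defined and $\vartheta/3$-close on $\mathcal D$. We require the same of $\phi(y-te_1)$, with $\epsilon\equiv0$.

### Step 1. A background with nonconstant $Q$

By §4 there are points $p_\pm=(c_\pm,\pm R/2,0,\dots,0)$ with $|c_\pm|\le R/8$ and $\partial_1\phi(p_\pm)=0$. Consider the initial datum
$$\phi(y)+\sigma\,(y_1-c_+)^6\,\zeta(8|y-p_+|/R).$$
The equation $u_t=\mathcal H(u)$ determines a formal Taylor series in $t$ with this datum. By Borel's lemma, it is the Taylor series of a function
$$\bar u=\phi(y-te_1)+\psi(y,t),$$
where $\psi$ is smooth and supported in $\{|y-p_+|\le R/8\}$. The norm $\|\psi\|_{C^2(\mathcal D)}$ can be made arbitrarily small: take $\sigma$ small, and cut off the terms $t^j$, $j\ge3$, close to $t=0$.

At $(p_+,0)$ the quantities $D\bar u,\bar u_t,D\bar u_t,\bar u_{tt}$ do not depend on $\sigma$, while $\bar u_{ttt}$ changes by $720\sigma$. Nothing changes at $p_-$. So we can fix $\sigma$ and $\psi$ such that $u^{\rm in}+\psi$ is $\vartheta/2$-close and
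$$Q_+\ne Q_-,\qquad Q_\pm:=Q[\bar u](p_\pm,0).$$

Suppose $u$ is $\vartheta$-close and $\|u-\bar u\|_{C^4}\le r$ on $\mathcal D\cap\{|y'|\ge R/4\}$. Then $|u_t(p_\pm,0)|\le r$. For small $r$, (4.1) gives $|\gamma(p'_\pm,0)-c_\pm|\le Cr$, and $\gamma$ has bounded gradient nearby. So every fold point with $|t|\le r$ and $|y'-p'_\pm|\le2r$ lies within $Cr$ of $(p_\pm,0)$.

By (4.5) we can therefore fix $r\in(0,R/16)$, depending only on $\bar u$, so that every such $u$ satisfies
$$\Big|\frac{v_2}{v_1}-1-Q_\pm d\Big|\le\tfrac14|Q_+-Q_-|\,d\qquad\text{where }|t_1|,|t_2|\le r,\ \ |y'-p'_\pm|\le2r.\tag{5.1}$$
Put $r_1=r/(16C_0)$.

### Step 2. Closing up

Choose a smooth function $\Xi(y)$ that is positive for $|y|<3R$, equals $9R^2-|y|^2$ for $|y|\ge5R/2$, and equals $\bar u(y,0)^2$ for $r_1/8\le|y|\le2R$. Then $\hat M_0=\{|x|^2=\Xi(y)\}$ is a smooth sphere, independent of $\delta$.

Its Euclidean mean curvature flow $\hat M_t$ is $O(2)$-invariant. For a short time, its part over $\{|y|\le2R\}$ is the graph of a smooth function $\hat u$. Where $|y|\ge r_1/4$ in $\mathcal D$, the difference $\hat u-\bar u$ vanishes to infinite order at $t=0$. Extend this difference by zero to $t<0$, and define on $\mathcal D$
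$$\tilde u=\bar u+\zeta\Big(\frac{|Y|}{r_1}\Big)\big(u^{\rm in}-\phi(Y)\big)+\Big(1-\zeta\Big(\frac{|Y|}{r_1}\Big)\Big)\zeta\Big(\frac t{2\delta}\Big)(\hat u-\bar u).$$

The last term is $O(\delta^N)$ in every $C^j$, for every $N$. So by Proposition 8(3), the difference $\tilde u-(u^{\rm in}+\psi)$ is $O(\delta^{1/5})$ in every $C^j$. It is supported in $\{|Y|\ge r_1/2\}$. For small $\delta$ it follows that:

- $\tilde u$ is $2\vartheta/3$-close;
- $\mathcal E(\tilde u)$ is negligible on $\{|y'|\le R/4\}$, where $\psi=0$;
- $\tilde u=\hat u$ when $0\le t\le\delta$ and $|Y|\ge r_1$.

### Step 3. Removing the error along the fold

Let $y_1=\gamma(y',t)$ be the fold of $\tilde u$, and put $\xi=y_1-\gamma$. For $|(y',t)|\le16r_1$ and $\rho'>0$, we define functions $a_j(y',t)$, $j\ge2$, recursively. Suppose
$$\mathcal E\Big(\tilde u+\sum_{2\le i<j}a_i\xi^i\Big)=b_j(y',t)\,\xi^{j-2}+O(\xi^{j-1}).$$
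Adding $a_j\xi^j$ changes $b_j$ by
$$j(j-1)\,a_j\,\big[|D\xi|^2-W^{-2}(D\tilde u\cdot D\xi)^2\big]_{\xi=0}.$$
The bracket is tempered and at least $W^{-2}\ge c$. Choose $a_j$ to cancel $b_j$.

The function $b_j$ is a Taylor coefficient of $\mathcal E(\tilde u)$ plus a polynomial in the derivatives of the earlier $a_i$. This polynomial has tempered coefficients and no constant term. By induction, every $a_j$ is negligible for the weight $\rho'$, and vanishes when $0\le t\le\delta$ and $|y'|\ge r_1$.

Choose $\sigma_j\le r_1$ decreasing to zero fast enough, independently of $\delta$. Then the Borel sum
$$\omega=\zeta\Big(\frac{|(y',t)|}{16r_1}\Big)\sum_{j\ge2}a_j\,\xi^j\,\zeta(\xi/\sigma_j)$$
is negligible for $\rho'$ in the variables $(\xi,y',t)$. Since $\gamma$ is tempered, the same is true in the variables $(y,t)$. So $\omega$ extends smoothly by zero, and it is negligible for $\rho\ge\rho'$.

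Put $u=\tilde u+\omega$. For small $\delta$, this function is $\vartheta$-close and satisfies (5.1). It has the same fold as $\tilde u$, because $d\omega=0$ there. For $0\le t\le\delta$, it equals $\hat u$ on a neighbourhood of $\{|y|\ge3r_1\}$.

For $0\le t\le\delta$, **define $M_t$** by replacing the part of $\hat M_t$ over $\{|y|<3r_1\}$ by the graph of $u$. Put
$$E=\zeta\big(|(y,t)|/(8r_1)\big)\,\mathcal E(u).$$
Then $E=\mathcal E(u)$ for $0\le t\le\delta$. The function $E$ is negligible for $\rho$, so it is smooth on $\mathcal D$. It vanishes to infinite order on the fold. Taylor's theorem in $t$ gives
$$|\partial^aE(y,t)|\le C_{a,N}\,\delta^{1/5}\,|t-t_*(y)|^N\qquad\text{for all }a,N.\tag{5.2}$$

### Step 4. One metric for both branches

Apply §4 to $u$, and define on $\Omega$
$$E_i=(-1)^{i+1}(E/W)(y,t_i).$$
By (5.2), (A) and Lemma 9, these functions are negligible for the weight $d$. By (B), every graph point at which $E\ne0$ lies in $\Omega$, and the $E_i$ are supported in $\{|t_1|,|t_2|,|y'|\le r/2\}$.

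We solve the underdetermined linear system
$$E_i+\operatorname{div}Z_i+\mu v_i=0,\qquad dt_1(Z_i)=dt_2(Z_i)=0\qquad(i=1,2),\tag{5.3}$$
by an elimination in the spirit of [Gr, §2.3.8].

Use the coordinates $\Phi$, and write $y'=(y_2,y'')$, where $y''$ is absent if $n=3$. Let $\mathcal J$ be the Euclidean volume density in these coordinates. Both $\mathcal J$ and $\mathcal J^{-1}$ are tempered.

Choose smooth $\chi_\pm(y_2)\ge0$ with integral $1$, supported in $\{|y_2\mp R/2|<r\}$. For $|t_1|,|t_2|,|y''|<r$ put
$$I_i=\int E_i\,\mathcal J\,dy_2,\qquad V_\pm=\int\chi_\pm\,\frac{v_2}{v_1}\,dy_2 .$$
The $I_i$ are negligible, because $d$ is constant along the lines of integration. The $V_\pm$ are tempered, and (5.1) gives $|V_+-V_-|\ge\frac12|Q_+-Q_-|\,d$. So the solutions $m_\pm(t_1,t_2,y'')$ of
$$m_++m_-=-I_1,\qquad V_+m_++V_-m_-=-I_2$$
are negligible. They are supported where $|t_1|,|t_2|,|y''|\le r/2$, and we extend them by zero. Put
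$$\mu=\frac{m_+\chi_++m_-\chi_-}{v_1\mathcal J},\qquad Z_i=-\frac1{\mathcal J}\Big(\int_{-\infty}^{y_2}(E_i+\mu v_i)\,\mathcal J\,dy_2\Big)\frac{\partial}{\partial y_2},$$
where $\partial/\partial y_2$ is the coordinate field of $\Phi$. These solve (5.3).

By the choice of $m_\pm$, the integrals of $(E_i+\mu v_i)\mathcal J$ over whole lines vanish for both $i$. Hence $\mu,Z_1,Z_2$ are supported in
$$\Omega'=\{|t_1|,|t_2|\le r/2,\ |y'|\le3R/4\}\subset\Omega,$$
and they are negligible.

Let $g$ be the metric of Lemma 4 with $p=2$. By Lemma 9, $g-g_0$ is negligible in Cartesian coordinates, and it is supported in $\Omega'$. For each $d_0>0$, the set $\Omega'\cap\{d\ge d_0\}$ is compact, again by Lemma 9. So all derivatives of $g-g_0$ tend to zero at $\partial\Omega$. Thus $g$ extends by $g_0$ to a smooth metric on $\mathbb R^{n+1}$, Euclidean outside a compact set, with
$$\|g-g_0\|_{C^j}\le C_j\delta^{1/5}\qquad\text{for all }j.$$

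### Step 5. Conclusion

Let $0\le t\le\delta$, and consider a point of $M_t$ other than a vertex $(0,te_1)$, $t\in\delta K$.

If the point lies in $\Omega$, then $M_t$ is locally $\{t_i=t\}$ for $i=1$ or $2$. By (4.4), $\mathcal R_{g_0}(t_i)=E_i$ there. So (2.3) and (5.3) give $\mathcal R_g(t_i)=0$.

If the point lies outside $\Omega$, then the Euclidean flow equation holds there, and $g=g_0$ to infinite order.

So $M_t$ is a smooth mean curvature flow for $g$ away from the vertices. Its mean curvature equals its normal speed. By (2.3), this is at most $2|u_t|\le C$ over $\mathcal D$. Elsewhere it is the speed of the fixed smooth flow $\hat M_t$. Hence $|H|\le C$, uniformly in $\delta$.

For $t\notin\delta K$ we have $u>0$, so $M_t$ is a smooth embedded sphere. At $y=te_1$ it has the Euclidean principal curvature $1/(uW)\asymp1/\epsilon(t)$. So $\sup|A|\to\infty$ as $t\uparrow\min\delta K$, for $g$ as well as for $g_0$. For $t\in\delta K$ we have $u=\phi(Y)+\omega$ near the vertex. The vertex is therefore singular, with tangent cone $\{|x|=\alpha|y|\}$.

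The area of $M_t$ in the ball of radius $\sigma$ about $(0,te_1)$ is $O(\sigma^n)$, and $H$ is bounded. Cutting test functions off in this moving ball therefore costs $O(\sigma^{n-1})$. Letting $\sigma\to0$ shows that the first variation has no singular part and that Brakke's inequality holds, with equality.

Finally, replace $M_t$ by $\delta^{-1/2}M_{\delta t}$, and $g_{ij}(X)$ by $g_{ij}(\delta^{1/2}X)$. The set of singular times becomes $K$, and
$$|H|\le C\delta^{1/2},\qquad \|g-g_0\|_{C^k}\le C_k\delta^{1/5}.$$
Taking $\delta$ small proves Theorem 1. ∎

## 6. Proof of Theorem 2

Here the model at scale $\epsilon$ is the bowl soliton. Its tip runs along a circle with speed $1/\epsilon$, and the flow is singular whenever $\epsilon=0$.

Let $n\ge2$ and $m=n-1$. Near a round circle of length $2\ell$, the Euclidean metric is $(1-\pi Y_1/\ell)^2ds^2+|dY|^2$, where $Y\in\mathbb R^n$. A compactly supported change of size $O(1/\ell)$ in $C^k$ makes it the flat product metric on $(\mathbb R/2\ell\mathbb Z)\times\{|Y|\le2\}$. Fix a large $\ell$. We work in this product and write $g_0$ for its metric.

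### Step 1. The arrival time on the circle

List the bounded gaps of $K$ in order of decreasing length $l_j$. Covering $K$ by intervals of length $l_j/2$ takes at least $j$ intervals. The dimension hypothesis therefore gives $l_j=O(j^{-N})$ for every $N$. It also gives $|K|=0$.

Choose $\lambda_j=cj^{-2}$ with $\sum\lambda_j=\ell$. Integrating the function equal to $\lambda_j/l_j$ on the $j$th gap gives a homeomorphism $[\min K,\max K]\to[0,\ell]$. It sends the $j$th gap to an interval $(s_j,s_j+\lambda_j)$.

Let $b(\sigma)=c\exp(-\frac1\sigma-\frac1{1-\sigma})$, normalized to have integral $1$ on $(0,1)$. Put
$$\epsilon_1(s)=\frac{l_j}{\lambda_j}\,b\Big(\frac{s-s_j}{\lambda_j}\Big)\ \text{ on }(s_j,s_j+\lambda_j),\qquad\epsilon_1=0\ \text{ elsewhere in }[0,\ell].$$
Then
$$|\epsilon_1^{(i)}|\le C_{i,\eta}\,\lambda_j^{-i}(l_j/\lambda_j)^\eta\,\epsilon_1^{1-\eta}\le C'_{i,\eta}\,\epsilon_1^{1-\eta}.$$

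Let $\varphi(s)=\delta\big(\min K+\int_0^s\epsilon_1\big)$ on $[0,\ell]$, extended to be even and $2\ell$-periodic. Then $\varphi$ is smooth, and $\epsilon=|\varphi'|$ is smooth and satisfies (2.1). The set $\Gamma=\{\epsilon=0\}$ is totally disconnected. Since $|K|=0$, we have $\varphi(\Gamma)=\delta K$.

### Step 2. The bowl

Let $B(r)$, $r=|Y|$, be the smooth entire radial solution of
$$\frac{B''}{1+B'^2}+\frac mrB'=1,\qquad B(0)=0.$$
By [CSS, §2], $q:=B'-r/m$ is $O(1/r)$. We use the following fact, proved by comparison with $\pm Cr^{\beta-1}$:

$(*)$ If $f'+af=O(r^\beta)$ and $a\ge cr$ for large $r$, then $f=O(r^{\beta-1})$.

The function $q$ satisfies
$$q'+\Big(\frac rm+\frac mr\Big)q+2q^2+\frac mrq^3=-\frac1m.$$
Differentiating and applying $(*)$ inductively gives $q^{(j)}=O(r^{-1-j})$. Thus $B-r^2/(2m)\in S^\eta$ for all $\eta>0$. With $B_\epsilon=\epsilon^2B(|Y|/\epsilon)$ we obtain
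$$B_\epsilon-\frac{|Y|^2}{2m}\in\mathcal A^0_2,\qquad \epsilon^2+|DB_\epsilon|^2\asymp\rho^2.\tag{6.1}$$

Now let $L$ be the linearization of the bowl equation. For radial functions, $Lw=f$ reads
$$w''+aw'=(1+B'^2)f,\qquad a=\frac{m(1+B'^2)}r-\frac{2B'B''}{1+B'^2}.$$
The function $a-m/r$ is smooth and odd. So an integrating factor gives a smooth even solution with $w(0)=0$, depending linearly on $f$.

For large $r$, $a-r/m$ satisfies the estimates of $S^{-1}$. If $f\in S^{\beta-2}$, then differentiating and applying $(*)$ gives $w^{(j+1)}=O(r^{\beta-1-j})$. Hence $L$ has a continuous right inverse $S^{\beta-2}\to S^\beta$ on radial functions, for every $\beta>0$.

### Step 3. A solution to infinite order

Put
$$\mathcal P(T)=|\nabla T|\,\mathcal R_{g_0}(T)=1+\Delta T-\frac{\nabla^2T(\nabla T,\nabla T)}{|\nabla T|^2}.$$
This is a smooth function $\mathsf P$ of the jet
$$\mathbf jT=(T_s/\rho,\ DT/\rho,\ D^2T,\ DT_s,\ T_{ss}),$$
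as long as the first two entries are not both zero. By (6.1), the model jet
$$\mathbf j_0=(\varphi'/\rho,\ -DB_\epsilon/\rho,\ -D^2B_\epsilon,\ 0,\ 0)\in\mathcal A_0^0$$
stays in a compact subset of this domain. Since $\varphi'=\pm\epsilon$, the bowl equation says that $\mathsf P(\mathbf j_0)=0$.

Let $\mathcal N(w)=\mathcal P(\varphi-B_\epsilon+w)$ and $\beta_0=9/4$. By (6.1) and (2.1),
$$\mathbf j(\varphi-B_\epsilon)-\mathbf j_0\in\mathcal A^0_1\subset\mathcal A^{3/4}.$$
So $\mathcal N(0)\in\mathcal A^{3/4}$. Moreover, for $w\in\mathcal A^{9/4}$, the differential $d\mathsf P$ at $\mathbf j(\varphi-B_\epsilon+w)$ differs from $d\mathsf P(\mathbf j_0)$ by an element of $\mathcal A^{1/4}$.

For $w'\in\mathcal A^\beta$ we have $\mathbf jw'\in\mathcal A^{\beta-2}$, and the three entries containing $\partial_s$ lie in $\mathcal A^{\beta-1}$. Applying $d\mathsf P(\mathbf j_0)$ to the other two entries gives $L_\epsilon w'$. So (2.2) holds. Lemma 3 gives a radial $w\in\mathcal A^{9/4}$ with $\mathcal N(w)$ negligible.

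Let $F=|Y|^2/(2m)-B_\epsilon+w\in\mathcal A^0$, extended by zero over $\Gamma$. Fix a small $r_0$ and put
$$T=\frac{1-|Y|^2}{2m}+\zeta(|Y|/r_0)\,(\varphi+F).$$
For $|Y|\le r_0/2$ this is the solution just constructed, up to a constant. For $|Y|\ge r_0/2$ it is $O(\delta^{1/5})$-close in every $C^j$ to $(1-|Y|^2)/(2m)$, the arrival time of the shrinking cylinder.

So for small $\delta$, the function $T$ is tempered, $|\nabla T|\asymp\rho$, and $\{T=0\}=\{|Y|=1\}$. The error $\mathcal P(T)$ is negligible and supported in $\{|Y|\le r_0\}$.

### Step 4. The metric and the flow

Apply Lemma 4 with $p=1$, $Z_1=0$ and $\mu=-\mathcal P(T)$. This gives
$$g=g_0-\mathcal P(T)\,\frac{dT\otimes dT}{|\nabla T|^2},\qquad \mathcal R_g(T)=0\ \text{ on }\{\rho>0\}.$$
The tensor $g-g_0$ is negligible. So $g$ extends smoothly across $\Gamma\times\{0\}$, and it is almost Euclidean for small $\delta$. The hypersurface $M_0=\{|Y|=1\}$ is smooth and strictly mean-convex.

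Let $s_0\in\Gamma$. The function $\epsilon$ vanishes to infinite order at $s_0$, and $|F|\le C\epsilon^{1/5}$. So near $(s_0,0)$,
$$T(s,Y)=T(s_0,0)-\frac{|Y|^2}{2m}+O(|s-s_0|^N)\qquad\text{for all }N.\tag{6.2}$$
The Hessian in this expansion satisfies $1+\Delta T-\nabla^2T(e,e)=0$ for every unit vector $e$ in the $Y$-directions. This gives both viscosity inequalities at the critical points. At all other points $T$ is a classical solution.

Hence $\max\{T-t,-1/(2m)\}$, extended as a constant outside the tube, is a viscosity solution of the level set equation for $t\ge0$. By uniqueness [ES, Il], the level set flow of $M_0$ is $\{T=t\}$.

This flow is smooth wherever $\nabla T\ne0$, that is, off $\Gamma\times\{0\}$. By (6.2), its blow-up at each point of $\Gamma\times\{0\}$ is the shrinking cylinder $\mathbb R\times S^{n-1}$. So the spacetime singular set is homeomorphic to $\Gamma$, and the set of singular times is
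$$T(\Gamma\times\{0\})=\frac1{2m}+\delta K .\qquad∎$$

## References

[Al] H. Alencar, *Minimal hypersurfaces of $\mathbb R^{2m}$ invariant by $SO(m)\times SO(m)$*, Trans. AMS 337 (1993).

[AAG] S. Altschuler, S. Angenent, Y. Giga, *Mean curvature flow through singularities for surfaces of rotation*, J. Geom. Anal. 5 (1995).

[CHS] L. Caffarelli, R. Hardt, L. Simon, *Minimal surfaces with isolated singularities*, Manuscripta Math. 48 (1984).

[Ch] J. Chen, *Degenerate neckpinches at the first $N$ singular times*, arXiv:2611.01419.

[CSS] J. Clutterbuck, O. Schnürer, F. Schulze, *Stability of translating solutions to mean curvature flow*, Calc. Var. PDE 29 (2007).

[CM] T. Colding, W. Minicozzi, *The singular set of mean curvature flow with generic singularities*, Invent. Math. 204 (2016).

[Co] A. Cooper, *A characterization of the singular time of the mean curvature flow*, Proc. AMS 139 (2011).

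[DHS] J. Daniels-Holgate, O. Hershkovits, G. Székelyhidi, *Generic mean curvature flow has finitely many singularities*, arXiv:2610.12763.

[ES] L. C. Evans, J. Spruck, *Motion of level sets by mean curvature I*, J. Differential Geom. 33 (1991).

[Gr] M. Gromov, *Partial Differential Relations*, Springer, 1986.

[Ha] Y. Han, *Singularities of mean curvature flow with bounded mean curvature and Morse index*, arXiv:2501.05489.

[Hu] G. Huisken, *Flow by mean curvature of convex surfaces into spheres*, J. Differential Geom. 20 (1984).

[Il] T. Ilmanen, *Generalized flow of sets by mean curvature on a manifold*, Indiana Univ. Math. J. 41 (1992).

[LeS] N. Le, N. Šešum, *The mean curvature at the first singular time of the mean curvature flow*, Ann. IHP Anal. Non Linéaire 27 (2010).

[LW] H. Li, B. Wang, *The extension problem of the mean curvature flow (I)*, Invent. Math. 218 (2019).

[LiS] L. Lin, N. Šešum, *Blow-up of the mean curvature at the first singular time of the mean curvature flow*, arXiv:1302.1133.

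[Liu] Zichang Liu, *Blow up of compact mean curvature flow solutions with bounded mean curvature*, arXiv:2403.16515.

[LM] R. Lockhart, R. McOwen, *Elliptic differential operators on noncompact manifolds*, Ann. Scuola Norm. Sup. Pisa 12 (1985).

[Man] C. Mantegazza, *Lecture Notes on Mean Curvature Flow*, Birkhäuser, 2011.

[Mar] S. Marshall, *Deformations of special Lagrangian submanifolds*, D.Phil. thesis, Oxford, 2002.

[Mi] T. Miura, *An example of a mean-convex mean curvature flow developing infinitely many singular epochs*, J. Geom. Anal. 26 (2016).

[Si] L. Simon, *Stable minimal hypersurfaces in $\mathbb R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\mathbb R^\ell$*, Ann. of Math. 197 (2023).

[St] M. Stolarski, *Existence of mean curvature flow singularities with bounded mean curvature*, Duke Math. J. 172 (2023).

[SS] M. Stolarski, W.-B. Su, *Existence of Lagrangian mean curvature flow singularities with bounded mean curvature*, arXiv:2611.06248.

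[Ts] R. Tsiamis, *Mean curvature flows with prescribed singular sets*, arXiv:2604.14139.

[Ve] J. Velázquez, *Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow*, Ann. Scuola Norm. Sup. Pisa 21 (1994).

[Wh] B. White, *The size of the singular set in mean curvature flow of mean-convex sets*, J. AMS 13 (2000).

[Ze] L. Zeng, *Finiteness of connected components of the singular set for mean curvature flow with cylindrical singularities*, arXiv:2612.10428.
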